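# Coherence and overconvergence of relative log rigid cohomology: the case of a proper log smooth morphism of pairs

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $f$ be a proper morphism of fine log schemes of characteristic $p>0$ which is log smooth over an open subscheme of the base. We prove that the relative log rigid cohomology of $f$ with coefficients in any overconvergent isocrystal is coherent, satisfies base change and forms an overconvergent isocrystal. For trivial log structures this proves the Tsuzuki–Shiho generalization of Berthelot's conjecture, which concerns partially overconvergent isocrystals over an arbitrary formal base. We prove the version with Frobenius structures when the Frobenius lift of the base is flat on the generic fibre, and we show that it can fail otherwise.

**Contents**

§1. Introduction
§2. Log frames and relative log rigid cohomology
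§3. Tubes of finite radius and Čech complexes
§4. Independence of the radius
§5. Lattices and finiteness
§6. Base change over an affinoid
§7. Coherence and overconvergence
§8. Frobenius structures
References

## 1. Introduction

We begin by recalling the conjecture and the known cases of it.

Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, residue field $k$ and fraction field $K$. A *pair* $(S,\bar S)$ is an open immersion of $k$-varieties. A *frame* $\mathfrak S=(S,\bar S,\mathfrak S)$ is a pair together with a closed immersion of $\bar S$ into a formal $V$-scheme. Fix a base frame $\mathcal B=(\mathcal B_0,\mathcal B_0,\mathcal B)$ and a morphism $f\colon (X,\bar X)\to(S,\bar S)$ of pairs over $\mathcal B_0$ such that

$$\bar X\to\bar S\text{ is proper},\qquad X=f^{-1}(S),\qquad X\to S\text{ is smooth}.\tag{1.0.1}$$

Let $E$ be an overconvergent isocrystal on $(X,\bar X)/\mathcal B$. For a frame $\mathfrak T=(T,\bar T,\mathfrak T)$ over $(S,\bar S)/\mathcal B$, let $R^qf_{\mathfrak T*}E$ be the relative rigid cohomology of the base change of $f$ to $\bar T$. Berthelot's conjecture [B1, (4.3)] was generalized by Tsuzuki [T, §4] and then put in the following form by Shiho.

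**Conjecture** ([Sh1, Conjecture 5.3], [Sh2, Conjecture 0.1]). *There is a unique overconvergent isocrystal on $(S,\bar S)/\mathcal B$ whose value on every frame $\mathfrak T$ that is smooth over $\mathcal B$ around $T$ is $R^qf_{\mathfrak T*}E$, the transition maps being the base change morphisms. If $\mathcal B$ has a Frobenius lift and $E$ is an $F$-isocrystal, then this isocrystal is an $F$-isocrystal.*

Berthelot and Tsuzuki treated liftable morphisms. Shiho [Sh2] proved a weaker statement, in which only certain frames are allowed, when $\mathcal B=\operatorname{Spf}V$ and either $S$ is smooth or $E$ has a Frobenius structure. Caro [Ca] proved a version for arithmetic $\mathcal D$-modules, and Xu [X] treated convergent isocrystals. Ertl and Vezzani [EV] settled the original conjecture, with constant coefficients.

The strongest result so far is due to Qin [Q], who uses arithmetic de Rham stacks. It allows every $E$, for $\mathcal B=\operatorname{Spf}V$ and $\bar S$ proper. Qin also reports an independent proof by D'Addezio, which we have not seen. We do not claim that case as new.

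For log schemes, Shiho [Sh1] proved coherence when $S=\bar S$ and $f$ is integral and has a "log smooth parameter". To our knowledge, the conjecture was open for general pairs and for a general base $\mathcal B$, and its log version was open as well.

From now on all schemes and formal schemes carry fine Zariski log structures, and "smooth" in (1.0.1) means log smooth. Outside $S$ we assume nothing about $f$ except properness. Our results are the following four theorems.

**Theorem 1.1 (Coherence).** *Let $\mathfrak S=(S,\bar S,\mathfrak S)$ be any frame and let $E$ be an overconvergent isocrystal on $(X,\bar X)/\mathfrak S$. Then $R^qf_{\mathfrak S*}E$ is a coherent $j^\dagger\mathcal O$-module, and it vanishes for large $q$.*

**Theorem 1.2 (Base change).** *In (1.1), let $u\colon\mathfrak S'\to\mathfrak S$ be a morphism of frames with $\bar S'\to\bar S$ strict.*

*(1) If $u_K$ is flat on $]S'[$, then $u^*R^qf_{\mathfrak S*}E\to R^qf_{\mathfrak S'*}E$ is an isomorphism.*

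*(2) If $\bar X\to\bar S$ is integral and $E$ is locally free, then $Rf_{\mathfrak S*}E$ is perfect and $Lu^*Rf_{\mathfrak S*}E\to Rf_{\mathfrak S'*}E$ is an isomorphism.*

**Theorem 1.3 (Overconvergence).** *Let $E$ be an overconvergent isocrystal on $(X,\bar X)/\mathcal B$.*

*(1) There is a unique overconvergent isocrystal $R^qf_*E$ on $(S,\bar S)/\mathcal B$ with isomorphisms*

$$(R^qf_*E)_{\mathfrak T}\simeq R^qf_{\mathfrak T*}E,\tag{1.3.1}$$

*compatible with base change, for all frames $\mathfrak T$ which are formally log smooth over $\mathcal B$ along $T$. If all log structures are trivial, (1.3.1) holds whenever $]T[\,\to\mathcal B_K$ is flat.*

*(2) Suppose that $\mathcal B=\operatorname{Spf}V$, that $\mathcal B$ and $\bar S$ have trivial log structures, and that $E$ is locally free. Then (1.3.1) holds for every frame.*

Local freeness in (2) is automatic if $\bar X$ has trivial log structure. Thus (2) contains the form of the conjecture called S1 in Lazda's survey [L].

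**Theorem 1.4 (Frobenius).** *Suppose that $k$ is perfect, that all log structures are trivial, and that $\sigma$ is a Frobenius lift of $\mathcal B$. If $\sigma_K$ is flat (for example, if $\mathcal B$ is smooth over $V$) and $E$ is an $F$-isocrystal, then $R^qf_*E$ is an $F$-isocrystal. The flatness hypothesis cannot be omitted.*

The proof takes place over an affinoid close to $]S[$ and uses tubes of $\bar X$ of a fixed radius $r<1$. It rests on two independent facts.

* By smoothness, Newton's method retracts a tube onto a thinner one. Hence the de Rham cohomology is constant for $r$ in an explicit interval.
* By properness, restriction to a thinner tube factors, modulo any power of $\pi$, through the cohomology of coherent sheaves on a proper scheme.

Together these force the cohomology to be finitely generated. This last deduction is the method of Cartan–Serre and Kiehl [Ki1]. Newton's method with controlled denominators is in the spirit of Elkik [El]. Cohomology of finite radius was studied by Shiho [Sh2], and lattices in convergent isocrystals go back to Berthelot [B2, §2.4].

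In §2 and §3 we fix definitions and reduce to tubes of finite radius. The two facts above are proved in §4 and §5. In §6 we study base change over an affinoid. We deduce (1.1)–(1.3) in §7 and prove (1.4) in §8.

**Notations.** (1) Varieties are separated of finite type over $k$. Formal schemes are noetherian, separated and formally of finite type over $V$, and $\mathfrak S_K$ is Berthelot's generic fibre.

(2) A *radius* is an element of $|\bar K^\times|\cap(0,1)$.

(3) $\Omega^\bullet$ denotes continuous relative logarithmic differential forms.

## 2. Log frames and relative log rigid cohomology

In this section we recall the definitions that we need (cf. [CT], [Sh2, §4]).

We normalize frames by requiring $\bar S\to\mathfrak S$ to be an exact closed immersion defined by an ideal of definition. Any closed immersion is brought into this form by its *exactification* ([Sh1, Proposition 2.10], [NS, §2]). This is locally the completion along $\bar S$ of a log étale modification. For trivial log structures it is just the completion. Thus $\mathfrak S_K=\,]\bar S[$.

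Suppose that $\mathfrak S=\operatorname{Spf}\Lambda$ and $\bar S=\operatorname{Spec}\Lambda/J$. Choose finitely many $g_l\in\Lambda$ with $S=\bigcup_l\bar S_{g_l}$. For a quasi-compact rigid space $Y$ over $\mathfrak S_K$, set $Y_\lambda=\{\max_l|g_l|\ge\lambda\}$. The $Y_\lambda$ with $\lambda<1$ are cofinal among the strict neighborhoods of $Y_1$. We use the following facts from [B2, §2.1].

**(2.0.1)** The functor $j^\dagger$ is exact, and $R\Gamma(Y,j^\dagger\mathcal F)=\varinjlim_\lambda R\Gamma(Y_\lambda,\mathcal F)$.

**(2.0.2)** The category of coherent $j^\dagger\mathcal O_Y$-modules is the filtered colimit of the categories of coherent $\mathcal O_{Y_\lambda}$-modules.

**(2.0.3)** A morphism of coherent $j^\dagger\mathcal O_Y$-modules is bijective if it is so on $Y_1$.

Let $(X,\bar X)\to(S,\bar S)$ be any morphism of pairs. A *frame over $(X,\bar X)/\mathfrak S$* is a frame $(Y,\bar Y,\mathfrak Y)$ over $\mathfrak S$ with a compatible morphism $(Y,\bar Y)\to(X,\bar X)$. As in [NS, §2], we require $\bar Y\to\bar X$ to be strict.

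**Definition 2.1.** An *embedding* is an affine frame $(U\cap X,U,\mathcal P)$ over $(X,\bar X)/\mathfrak S$ with the following properties. The scheme $U$ is open in $\bar X$ and lies over an affine open $\operatorname{Spf}\Lambda\subset\mathfrak S$ having a chart. Locally, $\mathcal P$ is the completion along $U$ of a log smooth $\operatorname{Spec}\Lambda$-scheme containing $U$ as an exact closed subscheme.

We write $\mathcal P=\operatorname{Spf}\mathcal A$ and $U=\operatorname{Spec}\mathcal A/I$, and we write $\Omega^\bullet_{\mathcal P}$ for $\Omega^\bullet_{\mathcal P/\mathfrak S}$. *Coordinates* on $\mathcal P$ are sections $m_1,\dots,m_n$ of the log structure such that the $d\log m_a$ form a basis of $\Omega^1_{\mathcal P}$.

Embeddings with coordinates exist locally on $\bar X$: embed a small affine open in a product of a log affine space and an affine space, and exactify. For a frame $\mathfrak Y$ over $(X,\bar X)/\mathfrak S$, let $\mathfrak Y\boxtimes\mathcal P$ be the exactification of $\bar Y\times_{\bar X}U\to\mathfrak Y\times_{\mathfrak S}\mathcal P$. This is the product in the category of such frames. It is an embedding if $\mathfrak Y$ is.

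**Lemma 2.2.** *Suppose that $\mathfrak Y$ is affine and that $\bar Y$ maps into $U$.*

*(1) There is a morphism of frames $v\colon\mathfrak Y\to\mathcal P$.*

*(2) If $\mathcal P$ has coordinates $m_a$, then $\mathfrak Y\boxtimes\mathcal P=\mathfrak Y[[\xi_1,\dots,\xi_n]]$, where $\mathrm{pr}_2^*m_a=(1+\xi_a)\,\mathrm{pr}_1^*v^*m_a$.*

*Proof.* (1) is formal log smoothness.

(2) The $m_a$ define a formally log étale map from $\mathcal P$ to the log affine $n$-space over $\mathfrak S$ [Ka, (3.12)]. Let $\mathfrak Y'$ be a frame over $\mathfrak Y$ with defining ideal $J'$. Morphisms $\mathfrak Y'\to\mathcal P$ then correspond to lifts of the sections $m_a|_{\bar Y'}$. By exactness these lifts form a torsor under $(1+J')^n$, which is trivialized by the $v^*m_a$. ∎

An *overconvergent isocrystal* $E$ on $(X,\bar X)/\mathfrak S$ consists of a coherent $j^\dagger\mathcal O$-module $E_{\mathfrak Y}$ for each frame $\mathfrak Y$ over $(X,\bar X)/\mathfrak S$, together with transitive pull-back isomorphisms.

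A *covering system* $\mathfrak U$ is a finite family of embeddings $(U_i,\mathcal P_i)$ with $\bar X=\bigcup U_i$. For $\mathbf i=(i_0,\dots,i_m)$, put $\mathcal P_{\mathbf i}=\mathcal P_{i_0}\boxtimes\dots\boxtimes\mathcal P_{i_m}$ and $U_{\mathbf i}=U_{i_0}\cap\dots\cap U_{i_m}$. By (2.2)(1), an isocrystal amounts to modules on the $\mathcal P_i$ and isomorphisms on the $\mathcal P_{ij}$ satisfying the cocycle condition. So our notion is the usual one.

By (2.2)(2), each $E_{\mathcal P}$ has an integrable log connection, and the transition maps are horizontal. Let $\nu\colon\mathcal P_{\bullet,K}\to\mathfrak S_K$ be the simplicial rigid space defined by $\mathfrak U$. We set

$$Rf_{\mathfrak S*}E:=R\nu_*(E_{\mathcal P_\bullet}\otimes\Omega^\bullet_{\mathcal P_\bullet}).$$

For trivial log structures this is the relative rigid cohomology of [B1] and [CT]. Independence of $\mathfrak U$ is verified after (3.2).

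## 3. Tubes of finite radius and Čech complexes

In this section we express $Rf_{\mathfrak S*}E$ through tubes of finite radius. Until the end of §6, $\mathfrak S=\operatorname{Spf}\Lambda$ is affine and $f$ satisfies (1.0.1).

Let $\mathcal G$ be a contravariant functor from embeddings to abelian groups. Assume that, for each $(U,\mathcal P)$, the groups $\mathcal G(\mathcal P|_{U'})$ for affine opens $U'\subset U$ form a sheaf $\mathcal G_{\mathcal P}$ without higher cohomology on affine opens. Let $\check C(\mathfrak U,\mathcal G)$ be the Čech complex with terms $\bigoplus_{\mathbf i}\mathcal G(\mathcal P_{\mathbf i})$, where $\mathbf i$ runs over all $(m+1)$-tuples. It computes $R\Gamma(\bar X,\mathcal C)$, where $\mathcal C^m=\bigoplus_{\mathbf i}(U_{\mathbf i}\to\bar X)_*\mathcal G_{\mathcal P_{\mathbf i}}$.

**Lemma 3.1.** *For every embedding $(U,\mathcal P)$, the complex $\mathcal C|_U$ is naturally quasi-isomorphic to*
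$$\mathcal G_{\mathcal P}\to\mathcal G_{\mathcal P\boxtimes\mathcal P}\to\mathcal G_{\mathcal P\boxtimes\mathcal P\boxtimes\mathcal P}\to\cdots.$$
*In particular, enlarging $\mathfrak U$ does not change the cohomology of $\check C(\mathfrak U,\mathcal G)$.*

*Proof.* Both complexes map to the double complex
$$D^{m,n}=\bigoplus_{\mathbf i}(U\cap U_{\mathbf i}\to U)_*\mathcal G_{\mathcal P_{\mathbf i}\boxtimes\mathcal P^{\boxtimes(n+1)}}.$$
Morphisms $\mathcal P_{\mathbf i}|_{U\cap U_{\mathbf i}}\to\mathcal P$ give a contracting homotopy of $\mathcal C^m|_U\to D^{m,\bullet}$. Over $U\cap U_j$, a morphism $\mathcal P^{\boxtimes(n+1)}\to\mathcal P_j$ gives one of $\mathcal G_{\mathcal P^{\boxtimes(n+1)}}\to D^{\bullet,n}$. These morphisms exist by (2.2)(1). ∎

Let $B=\operatorname{Sp}R$ be an affinoid with a morphism to $\mathfrak S_K$. Let $\rho(B)<1$ be the supremum on $B$ of the absolute values of elements of $J$. For $x\in\mathcal P_K\times_{\mathfrak S_K}B$, put $|x|=\max_{F\in I}|F(x)|$. Define
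$$T_r(\mathcal P)=\{|x|\le r\},\qquad T_{<r}(\mathcal P)=\{|x|<r\}.$$
The first space is affinoid and the second is quasi-Stein. Both are functorial in $\mathcal P$. Coherent sheaves on them have no higher cohomology [Ki2].

A *crystal of radius $s$ over $B$* is a family of coherent modules on the $T_s(\mathcal P)$, for all embeddings $\mathcal P$, with transitive pull-back isomorphisms. It again carries connections. For $r\le s$, let $\mathcal K_r(\mathcal P)$ and $\mathcal K_{<r}(\mathcal P)$ be the global sections of its de Rham complex on $T_r(\mathcal P)$ and $T_{<r}(\mathcal P)$. Taking total complexes, set
$$C_r(B)=\check C(\mathfrak U,\mathcal K_r),\qquad C_{<r}(B)=\check C(\mathfrak U,\mathcal K_{<r}).$$

We use the same notions over a quasi-compact base. On such a base, let $\mathcal M_r$ and $\mathcal M_{<r}$ be the derived direct images of the two simplicial de Rham complexes. Their derived sections over an affinoid open $B$ are $C_r(B)$ and $C_{<r}(B)$.

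**Lemma 3.2.** *Let $W\subset\mathfrak S_K$ be an affinoid open and let $E$ be an overconvergent isocrystal. For each radius $s$, $E$ comes from a crystal of radius $s$ over $W_\lambda$ for some $\lambda<1$. This crystal is unique up to increasing $\lambda$. Moreover*

$$R\Gamma(W,Rf_{\mathfrak S*}E)=R\varprojlim_{s\to1}R\Gamma(W,j^\dagger\mathcal M_s).\tag{3.2.1}$$

*Proof.* Apply (2.0.2) to the finitely many affinoids $T_s(\mathcal P_i)$, $T_s(\mathcal P_{ij})$, $T_s(\mathcal P_{ijk})$ over $W$. This gives modules and a cocycle over some $W_\lambda$. For a general embedding $(U,\mathcal P)$, pull these modules back along morphisms $\mathcal P|_{U\cap U_i}\to\mathcal P_i$ and glue by the cocycle. Uniqueness also follows from (2.0.2).

The space $\mathcal P_{\mathbf i,K}\times_{\mathfrak S_K}W$ is the increasing admissible union of the $T_s(\mathcal P_{\mathbf i})$. So (3.2.1) follows from (2.0.1). ∎

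By (3.1) and (3.2.1), $Rf_{\mathfrak S*}E$ is independent of $\mathfrak U$.

## 4. Independence of the radius

In this section we use the log smoothness of $X/S$ to compare tubes of different radii. Fix a crystal $E$ of radius $s$ over $B$. Tubes carry the log structures pulled back from the embeddings.

**Lemma 4.1.** *Let $r\le s$. Suppose that for each $r_1<r$ we are given $\theta>1$, a $B$-morphism*
$$H\colon T_{r_1}(\mathcal P)\times\{|t|\le\theta\}\to T_{<r}(\mathcal P),$$
*and a horizontal isomorphism $H^*E\simeq\mathrm{pr}^*E$, all compatible as $r_1$ varies. Then the endomorphisms $H_0^*$ and $H_1^*$ of $\mathcal K_{<r}(\mathcal P)$ are homotopic.*

*Proof.* Write $H^*\omega=\alpha+dt\wedge\beta$, where $\alpha$ and $\beta$ do not involve $dt$. The integral $\int_0^1\beta\,dt$ converges because $\theta>1$. The map $\omega\mapsto\int_0^1\beta\,dt$ is the required homotopy. ∎

**Proposition 4.2 (Poincaré lemma).** *Every morphism $v\colon(U,\mathcal P')\to(U,\mathcal P)$ induces a quasi-isomorphism $\mathcal K_{<r}(\mathcal P)\to\mathcal K_{<r}(\mathcal P')$. The induced map on cohomology is independent of $v$.*

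*Proof.* First consider $\mathrm{pr}_1\colon\mathcal P\boxtimes\mathcal P'\to\mathcal P$. By Mayer–Vietoris on $U$ we may assume that $\mathcal P'$ has coordinates. Then $\mathcal P\boxtimes\mathcal P'=\mathcal P[[\xi]]$, and (4.1) applies to $(x,\xi,t)\mapsto(x,t\xi)$. The same holds for $\mathrm{pr}_2$.

The graph of $v$ is a section of $\mathrm{pr}_2$. Hence $v^*=(\mathrm{pr}_2^*)^{-1}\mathrm{pr}_1^*$ on cohomology. ∎

Thus $U\mapsto H^q(\mathcal K_{<r}(\mathcal P))$ is a presheaf on the affine opens which admit an embedding. For any presheaf, the full and the ordered Čech complexes have the same cohomology. Let $C^o$ denote the ordered version of $C$, formed with strictly increasing tuples. The Čech spectral sequence gives

$$C_{<r}(B)\xrightarrow{\ \sim\ }C^o_{<r}(B).\tag{4.2.1}$$

The right hand side is a bounded complex.

**Lemma 4.3.** *Let $\mathcal P$ have coordinates, and write $dF=\sum_a\partial_aF\,d\log m_a$. Let $g$ be one of the $g_l$. Then there are $c\ge0$ and $h_1,\dots,h_n\in I$ such that*

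$$g^cF-\sum_ah_a\,\partial_aF\in I^2+J\mathcal A\qquad(F\in I).\tag{4.3.1}$$

*Proof.* Put $\mathcal A_1=(\mathcal A/(I^2+J\mathcal A))[1/g]$. Its spectrum $Y$ is an exact square-zero thickening of $U_g$ over $\bar S_g$. Since $U_g$ is log smooth over $\bar S_g$, there is a retraction $Y\to U_g$.

The canonical map $Y\to\mathcal P$ and the composite $Y\to U_g\to\mathcal P$ agree on $U_g$. By (2.2)(2) they differ by elements $\xi_a=e_a\in I\mathcal A_1$. The second map kills $I$, so $F+\sum e_a\partial_aF=0$ in $\mathcal A_1$ for all $F\in I$. Now clear denominators, using that $I$ is finitely generated. ∎

Fix a covering system whose members have coordinates, and fix one $c$ which works for all $\mathcal P_i$ and all $g_l$. Put $\mu=\mu(B)=\max_l\inf_B|g_l|^c$. Let $\mathcal I(B)$ be the set of radii $r$ such that

$$\rho(B)<\mu r,\qquad r<\mu^4,\qquad r<\mu s.\tag{4.3.2}$$

This is an interval, and it can only grow when $B$ is replaced by an affinoid mapping to $B$.

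**Theorem 4.4.** *For $r<r'$ in $\mathcal I(B)$, the restriction $C_{<r'}(B)\to C_{<r}(B)$ is a quasi-isomorphism.*

*Proof.* By (4.2) and the Čech spectral sequence, it suffices to treat $\mathcal K_{<r'}(\mathcal P)\to\mathcal K_{<r}(\mathcal P)$ when $\mathcal P$ is an affine open of some $\mathcal P_i$. By subdividing the interval we may assume that $r\ge r'^{3/2}$.

Choose $g=g_l$ with $|g^c|\ge\mu$ on $B$, and put $e_a=-h_a/g^c$. Then $|e_a(x)|\le|x|/\mu$. Recall that $T_s(\mathcal P\boxtimes\mathcal P)=T_s(\mathcal P)\times\{|\xi|\le s\}$. Set
$$G(x,t)=(x,te(x)),\qquad H=\mathrm{pr}_2\circ G.$$
Since $r'<\mu s$, these maps are defined for $|x|\le r_1<r'$ and $|t|\le\theta$, provided that $\theta r_1\le r'$. The crystal structure gives a horizontal isomorphism $H^*E\simeq G^*\mathrm{pr}_1^*E=\mathrm{pr}^*E$. Moreover $H_0^*$ is the identity.

For $F\in I$ we have $\mathrm{pr}_2^*F\equiv F+\sum\xi_a\partial_aF$ modulo $(\xi)^2\mathcal A[[\xi]]$. Therefore
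$$F(H(x,t))=(1-t)F(x)+t\,g^{-c}\Bigl(g^cF-\sum h_a\partial_aF\Bigr)(x)+\delta,\qquad|\delta|\le|t|^2|x|^2/\mu^2.$$
Since $|x|<\mu^4$, we have $|x|^2/\mu^2\le|x|^{3/2}$. By (4.3.1), for $\theta\ge1$ and $|t|\le\theta$,

$$|H(x,t)|\le\max\bigl(|1-t|\,|x|,\ \theta\rho(B)/\mu,\ \theta^2|x|^{3/2}\bigr).\tag{4.4.1}$$

Let $r''$ be $r$ or $r'$, and let $r_1<r''$. For $\theta>1$ close to $1$, (4.4.1) shows that $H$ maps $T_{r_1}\times\{|t|\le\theta\}$ into $T_{<r''}$. By (4.1), $H_1^*$ is homotopic to the identity on both $\mathcal K_{<r}$ and $\mathcal K_{<r'}$.

Taking $t=\theta=1$ in (4.4.1) gives $H_1(T_{<r'})\subset T_{<r}$. Hence $H_1^*\colon\mathcal K_{<r}\to\mathcal K_{<r'}$ is a homotopy inverse of the restriction. ∎

## 5. Lattices and finiteness

In this section we use the properness of $\bar X/\bar S$. The statements (5.1) and (5.2) need no smoothness.

Fix radii $r<r'\le s$. After replacing $B$ by $B\otimes_KK'$ for a finite extension $K'/K$, we may write $r=|\varpi|$ and $r'=|\varpi'|$ with $\varpi,\varpi'\in K'$. Put $\tau=\varpi/\varpi'$. Choose a subring $R^+\subset R$ which is topologically of finite type over $\mathcal O_{K'}$, contains the image of $\Lambda$, and satisfies $R^+[1/\pi]=R$.

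Let $A_r^+(\mathcal P)\subset\mathcal O(T_r(\mathcal P))$ be the closed subring generated by $R^+$, $\mathcal A$ and $\varpi^{-1}I$. It is a quotient of $R^+\langle X,Y\rangle$, where the $X$'s map to lifts of generators of $\mathcal A/I$ and the $Y$'s map to generators of $I$ divided by $\varpi$. Hence it is noetherian and $\pi$-adically complete, and $A_r^+[1/\pi]=\mathcal O(T_r)$. It is functorial in $\mathcal P$. For $\gamma\in\mathcal A$ we have $A_r^+(\mathcal P|_{U_\gamma})=A_r^+(\mathcal P)\langle1/\gamma\rangle$. Checking on generators gives

$$\varpi\,dA_r^+\subset A_r^+\otimes_{\mathcal A}\Omega^1_{\mathcal P}.\tag{5.0.1}$$

Write $A^+=A^+_{r'}$ and $E(\mathcal P)=\Gamma(T_{r'}(\mathcal P),E)$. A *lattice* in $E(\mathcal P)$ is a finite $A^+(\mathcal P)$-submodule which spans it over $K$.

**Lemma 5.1.** *There are lattices $L(\mathcal P)\subset E(\mathcal P)$, functorial in $\mathcal P$, such that:*

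*(1) $L(\mathcal P|_{U_\gamma})$ is generated by $L(\mathcal P)$ for every $\gamma\in\mathcal A$;*

*(2) $\varpi'\nabla L(\mathcal P)\subset L(\mathcal P)\otimes_{\mathcal A}\Omega^1_{\mathcal P}$.*

*Proof.* Choose any lattices $L_i\subset E(\mathcal P_i)$. Let $N_i\subset E(\mathcal P\boxtimes\mathcal P_i)$ be the lattice generated by $\mathrm{pr}_2^*L_i$. Define
$$L(\mathcal P)=\{m\in E(\mathcal P)\mid\mathrm{pr}_1^*m\in N_i\text{ for all }i\}.$$
This is an $A^+(\mathcal P)$-module, functorial in $\mathcal P$.

Let $L^0\subset E(\mathcal P)$ be any lattice. It is finitely generated, so $\pi^aL^0\subset L(\mathcal P)$ for large $a$. By (2.2)(1), $\mathrm{pr}_1$ has a section over $U\cap U_i$. Pulling $N_i$ back along it shows that, for large $a$, every $m\in L(\mathcal P)$ lies in $\pi^{-a}L^0$ over $U\cap U_i$. Since $L^0$ defines a coherent sheaf on $\operatorname{Spf}A^+(\mathcal P)$, we get
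$$\pi^aL^0\subset L(\mathcal P)\subset\pi^{-a}L^0.$$
Hence $L(\mathcal P)$ is a lattice. The same $a$ works over each $U_\gamma$.

(1) The module $L(\mathcal P)/\pi^aL^0$ is the kernel of
$$\pi^{-a}L^0/\pi^aL^0\to\bigoplus_iE(\mathcal P\boxtimes\mathcal P_i)/N_i.$$
Both sides are $\pi$-power torsion, so passing to $U_\gamma$ simply inverts $\gamma$ on both. This proves (1).

(2) We have $\Omega^1_{\mathcal P\boxtimes\mathcal P_i}=\mathrm{pr}_1^*\Omega^1_{\mathcal P}\oplus\mathrm{pr}_2^*\Omega^1_{\mathcal P_i}$. Let $\nabla_1$ be the first component of the connection. It kills $\mathrm{pr}_2^*L_i$. So (5.0.1) gives $\varpi'\nabla_1N_i\subset N_i\otimes\Omega^1_{\mathcal P}$. Now $\nabla_1\mathrm{pr}_1^*m=\mathrm{pr}_1^*\nabla m$, and $\Omega^1_{\mathcal P}$ is a finite projective $\mathcal A$-module. This proves (2). ∎

Let $L_r$ be the $A_r^+$-module generated by the image of $L$ in $\Gamma(T_r,E)$. By (5.0.1) and (5.1)(2), the modules
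$$\mathcal K^{+,j}_{r'}=\varpi'^{-j}L\otimes\Omega^j,\qquad\mathcal K_r^{+,j}=\varpi^{-j}L_r\otimes\Omega^j$$
form subcomplexes of $\mathcal K_{r'}$ and $\mathcal K_r$. Let $C^+_{r'}$ and $C_r^+$ be their Čech complexes. In each degree these are open bounded $R^+$-submodules of the Banach modules $C_{r'}(B)$ and $C_r(B)$.

**Proposition 5.2.** *For all $q$ and $N$ there are finitely many cocycles $w_l\in C^{+,q}_{r'}$ such that every cocycle $z\in C^{+,q}_{r'}$ satisfies*
$$z|_r\in\sum_lR^+w_l|_r+dC_r^{+,q-1}+\pi^NC_r^{+,q}.$$

*Proof.* Let $\mathfrak a\subset A^+$ be the ideal generated by $\varpi'^{-1}I$. Put
$$\mathrm{Fil}^M\mathcal K_{r'}^{+,j}=\mathfrak a^{\max(M-j,0)}\mathcal K_{r'}^{+,j}.$$
By (5.0.1) this is a functorial subcomplex. Restriction sends $\mathfrak a$ into $\tau A_r^+$, and $\varpi'^{-j}=\tau^j\varpi^{-j}$. So it sends $\mathrm{Fil}^M$ into $\tau^M\mathcal K_r^+$. Choose $M$ with $|\tau|^M\le|\pi|^N$.

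It suffices to show that $C_{r'}^+/\mathrm{Fil}^M$ has finite cohomology modules over $R^+$. Indeed, $R^+$ is noetherian, so we can then choose the $w_l$ to generate the image of the cocycles of $C_{r'}^{+,q}$ in $H^q(C^+_{r'}/\mathrm{Fil}^M)$.

Filter $C_{r'}^+/\mathrm{Fil}^M$ first by the degree of forms and then by powers of $\mathfrak a$. The graded pieces are finitely many complexes $\check C(\mathfrak U,\mathcal G)[-j]$, with
$$\mathcal G=(\mathfrak a^iL/\mathfrak a^{i+1}L)\otimes\Omega^j.$$

The ideal $\mathfrak a$ contains the image of $I$, and in particular $\pi$. Hence $A^+(\mathcal P)/\mathfrak a$ is a quotient of $\mathcal O(U)\otimes_\Lambda R^+$. Put $Z=\bar X\times_{\operatorname{Spec}\Lambda}\operatorname{Spec}R^+$. This scheme is proper over $R^+$ and affine over $\bar X$.

By (5.1)(1), $\mathcal G(\mathcal P|_{U_\gamma})=\mathcal G(\mathcal P)[1/\gamma]$. So $\mathcal G_{\mathcal P}$ is the direct image of a coherent sheaf on $Z\times_{\bar X}U$. All transition maps are $\mathcal O_Z$-linear, because a morphism of embeddings induces an inclusion of opens of $\bar X$.

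Thus the complex $\mathcal C$ of §3 comes from a bounded below complex of quasi-coherent $\mathcal O_Z$-modules. By (3.1) it is locally quasi-isomorphic to a complex of coherent modules, so its cohomology sheaves are coherent. By Grothendieck's finiteness theorem, $H^q(\check C(\mathfrak U,\mathcal G))$ is finite over $R^+$. ∎

**Theorem 5.3.** *For $r\in\mathcal I(B)$, the $R$-modules $H^q(C_{<r}(B))$ are finite.*

*Proof.* A finite extension of $K$ is harmless. Choose $r_0<r<r'<r_1$ in $\mathcal I(B)$. Let $C^+_{r_0}$ be an open bounded $R^+$-submodule of $C^{q-1}_{r_0}$ containing the image of $C_r^{+,q-1}$.

Let $z\in C^q_r$ be a cocycle. By (4.4), its class in $H^q(C_{<r})$ comes from $H^q(C_{<r_1})$. So there are a cocycle $z'\in C^q_{r'}$ and an element $b\in C_{r_0}^{q-1}$ with
$$z|_{r_0}=z'|_{r_0}+db.$$
The triples $(z,z',b)$ satisfying this equation form a Banach space which surjects onto the space of cocycles $z$. By the open mapping theorem there is an $a$ such that, whenever $z\in C_r^+$, we may take $z'\in\pi^{-a}C_{r'}^+$ and $b\in\pi^{-a}C_{r_0}^+$.

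Apply (5.2) to $\pi^az'$ with $N=a+1$. This gives
$$z|_{r_0}=\pi^{-a}\sum_l\alpha_lw_l|_{r_0}+db_0+\pi z_1|_{r_0},$$
where $\alpha_l\in R^+$, $b_0\in\pi^{-a}C_{r_0}^+$, and $z_1\in C_r^{+,q}$ is a cocycle. Repeat this with $z_1$, and so on. The resulting series converge. Hence the classes of the $w_l$ generate the image of $H^q(C_r)\to H^q(C_{r_0})$.

By (4.4), the composite
$$H^q(C_{<r_1})\to H^q(C_r)\to H^q(C_{r_0})\to H^q(C_{<r_0})$$
is bijective. Therefore $H^q(C_{<r_0})\simeq H^q(C_{<r})$ is finite. ∎

## 6. Base change over an affinoid

In this section we let $B$ vary. We first note that flatness is stable under affinoid base change.

**(6.0.1)** Let $M$ be a finite module over an affinoid $R$-algebra, and suppose that $M$ is flat over $R$. Then $M\hat\otimes_RR''$ is flat over $R''$ for every affinoid $R$-algebra $R''$.

Indeed, for a maximal ideal $\mathfrak m\subset R''$, the algebra $R''/\mathfrak m^n$ is finite over $R$. So $(M\hat\otimes_RR'')/\mathfrak m^n=M\otimes_RR''/\mathfrak m^n$ is flat over $R''/\mathfrak m^n$, and the local criterion of flatness applies.

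**Proposition 6.1.** *Let $B'=\operatorname{Sp}R'\to B$ be a morphism of affinoids, and let $r\in\mathcal I(B)$. Assume one of the following:*

*(a) $R'$ is flat over $R$;*

*(b) the modules $\Gamma(T_s(\mathcal P_{\mathbf i}),E)$, for strictly increasing $\mathbf i$, are flat over $R$.*

*Then $C_{<r}(B)\otimes_R^LR'\to C_{<r}(B')$ is a quasi-isomorphism. In case (b), $C_{<r}(B)$ is perfect.*

*Proof.* We use the bounded complexes $C^o$ of (4.2.1). By (5.3) there is a quasi-isomorphism $N\to C^o_{<r}(B)$, where $N$ is a bounded above complex of finite free $R$-modules. For $r_1<r$ in $\mathcal I(B)$, let $D_{r_1}$ be the cone of $N\to C^o_{r_1}(B)$. It is a complex of Banach modules.

For $r_0<r_1$ in $\mathcal I(B)$, the map $D_{r_1}\to D_{r_0}$ factors through the cone of $N\to C^o_{<r_1}(B)$. That cone is acyclic by (4.4). By the open mapping theorem, every cocycle of $D_{r_1}$ becomes a coboundary $db$ in $D_{r_0}$, with $\|b\|$ bounded by a constant times the norm of the cocycle.

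Write $R'=R\langle y\rangle/\mathfrak b$, with finitely many variables $y$. Applying the bound coefficientwise shows that $D_{r_1}\langle y\rangle\to D_{r_0}\langle y\rangle$ is zero on cohomology.

We claim that each term $M$ of $C^o_{r_1}(B)$ satisfies $\operatorname{Tor}_i^{R\langle y\rangle}(M\langle y\rangle,R')=0$ for $i>0$. In case (b) this follows from (6.0.1). In case (a), regard $M$ as a finite module over some $R\langle x\rangle$ and choose a resolution $L_\bullet$ by finite free $R\langle x\rangle$-modules. The Tor groups are the homology of $L_\bullet\otimes_{R\langle x\rangle}R'\langle x\rangle$. They vanish because $R'\langle x\rangle$ is flat over $R\langle x\rangle$ by (6.0.1).

Consequently the cone of $N\otimes_RR'\to C^o_{r_1}(B')$ is $D_{r_1}\langle y\rangle\otimes^L_{R\langle y\rangle}R'$. The Tor spectral sequence has finitely many terms in each total degree. So the cohomology of these cones is pro-zero as $r_1\to r$. Since $C^o_{<r}(B')=R\varprojlim_{r_1}C^o_{r_1}(B')$, the first assertion follows.

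In case (b), take $R'=R/\mathfrak b$ for all ideals $\mathfrak b\subset R$. Then $N\otimes_RR/\mathfrak b$ has no cohomology in negative degrees. So $N$ has finite Tor-dimension and is perfect. ∎

## 7. Coherence and overconvergence

In this section we let the radius tend to $1$ and prove (1.1)–(1.3).

*Proof of (1.1).* We may assume that $\mathfrak S$ is affine. Let $W\subset\mathfrak S_K$ be an affinoid open, and take radii $\rho(W)<r<r'<s$. For $\lambda$ close to $1$, (3.2) gives a crystal of radius $s$ over $W_\lambda$. Increasing $\lambda$ further, we may arrange that $r,r'\in\mathcal I(B_l)$ for each of the affinoids $B_l=\{|g_l|\ge\lambda\}\subset W$. These affinoids cover $W_\lambda$.

By (5.3), and by (6.1)(a) for affinoid subdomains, $\mathcal M_{<r}$ has coherent cohomology sheaves on $W_\lambda$. It is bounded by (4.2.1). By (4.4), $\mathcal M_{<r'}\to\mathcal M_{<r}$ is a quasi-isomorphism on $W_\lambda$.

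Thus the system $(j^\dagger\mathcal M_{<r})_{\rho(W)<r<1}$ is constant. It is interleaved with the system $(j^\dagger\mathcal M_s)_s$. Applying (3.2.1) to all affinoid opens of $W$, we find that restriction gives

$$Rf_{\mathfrak S*}E|_W\xrightarrow{\ \sim\ }j^\dagger\mathcal M_{<r}\qquad(\rho(W)<r<1).\tag{7.0.1}$$

The theorem follows because $j^\dagger$ is exact. ∎

*Proof of (1.2).* We may assume that $\mathfrak S'=\operatorname{Spf}\Lambda'$ and $\mathfrak S$ are affine. Let $J'$ be the ideal of $\bar S'$. The completions $\mathcal P'_i$ of $\mathcal P_i\times_{\mathfrak S}\mathfrak S'$ along $U_i\times_{\bar S}\bar S'$ form a covering system of $\bar X\times_{\bar S}\bar S'$. The ideal of $\mathcal P'_{\mathbf i}$ is generated by $J'$ and the ideal of $\mathcal P_{\mathbf i}$. So over an affinoid on which $|J'|<r$, the tubes of radius $r$ of $\mathcal P'_{\mathbf i}$ and of $\mathcal P_{\mathbf i}$ coincide.

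Choose affinoid opens $W'$ and $W$ with $u(W')\subset W$, and choose $r>\max(\rho(W),\rho(W'))$. Given $\lambda<1$, the maximum principle gives $u(W'_{\lambda'})\subset W_\lambda$ for $\lambda'$ close to $1$. By (7.0.1), the base change morphism is obtained by applying $j^\dagger$ to the morphisms of (6.1).

(1) If $u_K$ is flat everywhere, apply (6.1)(a). In general, both sides are coherent by (1.1), so by (2.0.3) we may restrict to $]S'[$. By the case just treated, this restriction replaces $\mathfrak S'$ by the frame $(S',S',\mathfrak S'|_{S'})$. On that frame $u_K$ is flat everywhere.

(2) Integrality can be read from the stalks of $M/\mathcal O^\times$. So each $\mathcal P_{\mathbf i}$ is integral and log smooth over $\mathfrak S$, and hence flat over it [Ka, (4.5)]. Comparing completed local rings [dJ, (7.1.9)] shows that $\mathcal P_{\mathbf i,K}\to\mathfrak S_K$ is flat. For $\lambda$ close to $1$ the modules of the crystal on the $T_s(\mathcal P_i)$ are locally free. Thus (6.1)(b) applies. ∎

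*Proof of (1.3).* (1) Put $\mathcal F(\mathfrak T)=R^qf_{\mathfrak T*}E$. Let $\mathfrak T$ be an affine frame of one of the two kinds in the statement. Let $v\colon\mathfrak T\to\mathfrak S$ be a morphism to an embedding of $\bar S$ over $\mathcal B$. Factor $v$ through its graph:
$$\mathfrak T\xrightarrow{\ \delta\ }\mathfrak T\boxtimes\mathfrak S\xrightarrow{\ \mathrm{pr}_2\ }\mathfrak S,\qquad\mathrm{pr}_1\circ\delta=\mathrm{id}.$$
By (2.2)(2), $\mathrm{pr}_1$ is flat.

We check that $\mathrm{pr}_2$ is flat on the tube of $T$. For a frame of the first kind, $\mathrm{pr}_2$ is strict and formally log smooth along $T$, hence formally smooth, hence flat. For a frame of the second kind, the tube of $T$ is open in $]T[\,\times_{\mathcal B_K}\mathfrak S_K$, and (6.0.1) applies.

By (1.2)(1), $\mathcal F$ commutes with base change along both projections. It therefore commutes with base change along the section $\delta$, and hence along $v$.

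Embeddings are frames of the first kind. So the coherent modules $\mathcal F(\mathfrak S)$ define an overconvergent isocrystal $R^qf_*E$. Its value on $\mathfrak T$ is $v^*\mathcal F(\mathfrak S)\simeq\mathcal F(\mathfrak T)$. This identification is independent of $v$, since two choices factor through $\mathfrak S\boxtimes\mathfrak S$. Uniqueness holds because an isocrystal is determined by its values on embeddings.

(2) For an embedding $\mathfrak S$ of $\bar S$, the space $\mathfrak S_K$ is smooth over $K$. Each $\mathcal F(\mathfrak S)$ is coherent and has a connection, so it is locally free. The morphism $\bar X\to\bar S$ is integral because $\bar S$ has trivial log structure. By (1.2)(2), each $R^q$ commutes with every base change $v\colon\mathfrak T\to\mathfrak S$. ∎

## 8. Frobenius structures

In this section $k$ is perfect and all log structures are trivial. Let $\sigma$ lift the $p^m$-th power Frobenius $F$ of $\mathcal B_0$, compatibly with an automorphism of $V$. An *$F$-isocrystal* is an isocrystal $E$ with an isomorphism $F^*E\simeq E$. The two assertions of (1.4) are (8.2) and (8.3) below.

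**Lemma 8.1.** *Let $\varphi\colon\bar X\to\bar X'=\bar X\times_{\bar S,F}\bar S$ be the relative Frobenius, and let $f'\colon\bar X'\to\bar S$ be the projection. Let $\mathfrak S$ be a frame on $(S,\bar S)$ and $E'$ an overconvergent isocrystal on $(X',\bar X')/\mathfrak S$. Then*
$$\varphi^*\colon R^qf'_{\mathfrak S*}E'\to R^qf_{\mathfrak S*}\varphi^*E'$$
*is bijective.*

*Proof.* By (1.1), (1.2)(1) and (2.0.3), we may assume that $S=\bar S$ and that $\mathfrak S$ is affine. Cover $X$ by affine opens $U$ having étale maps $(x_1,\dots,x_d)\colon U\to\mathbb G^d_{m,S}$. Their Frobenius twists $U'$ have étale coordinates $x'_a$ with $\varphi^*x'_a=x_a^{p^m}$.

Lift $U'$ to a formal scheme $\mathcal U'$ étale over $\hat{\mathbb G}^d_{m,\mathfrak S}$. Then $\mathcal U=\mathcal U'[x]/(x_a^{p^m}-x'_a)$ lifts $U$, and $\mathcal U\to\mathcal U'$ lifts $\varphi$. By (7.0.1), (4.2) and the Čech spectral sequence, it suffices to compare the de Rham complexes of such $\mathcal U'$ and $\mathcal U$ over an affinoid $B$. Their tubes do not depend on the radius once it exceeds $\rho(B)$.

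Let $M=\Gamma(\mathcal U'_K\times B,E')$ and $\theta_a=\nabla(x'_a\,\partial/\partial x'_a)$. In the basis $d\log x'_a$, the de Rham complex of $\mathcal U$ is
$$\bigoplus_{0\le\alpha_1,\dots,\alpha_d<p^m}x^\alpha\cdot\operatorname{Koszul}\bigl(M;\ \theta_1+\alpha_1/p^m,\dots,\theta_d+\alpha_d/p^m\bigr).$$
The summand $\alpha=0$ is the de Rham complex of $\mathcal U'$.

If $\alpha_a\ne0$, then $|\alpha_a/p^m|\ge|p|^{-1}$. Apply (5.1) with $|\varpi'|>\max(|p|,\rho(B))$. It shows that $\varpi'\theta_a$ preserves a lattice in $M$. So $\theta_a+\alpha_a/p^m$ is invertible, by a geometric series. Hence every summand with $\alpha\neq0$ is acyclic. ∎

**Theorem 8.2.** *If $\sigma_K$ is flat, the natural morphism $F^*R^qf_*E\to R^qf_*F^*E$ is an isomorphism. In particular, $R^qf_*$ preserves $F$-isocrystals.*

*Proof.* Let $\mathfrak T$ be an embedding of $\bar S$ over $\mathcal B$. Let $\mathfrak T^\sigma$ be the same formal scheme, with its structure maps composed with $F\colon\bar S\to\bar S$ and $\sigma\colon\mathcal B\to\mathcal B$. Then $\mathfrak T^\sigma_K\to\mathcal B_K$ is flat. By (1.3)(1),
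$$(F^*R^qf_*E)_{\mathfrak T}=(R^qf_*E)_{\mathfrak T^\sigma}=R^qf'_{\mathfrak T*}E',$$
where $E'$ is the pull-back of $E$ to $\bar X'$. Since $\varphi^*E'=F^*E$, the theorem follows from (8.1). ∎

**Proposition 8.3.** *Without a hypothesis on $\sigma$, the isocrystal $R^0f_*E$ attached to an $F$-isocrystal $E$ need not admit any Frobenius structure.*

*Proof.* Let $A^+=\mathbb Z_p[\epsilon_1,\epsilon_2]/(\epsilon_1,\epsilon_2)^2$. Put $A=A^+[1/p]$, and let $\mathfrak m$ be its maximal ideal. Take $\mathcal B=\operatorname{Spf}A^+$ and $S=\bar S=\mathcal B_0=\operatorname{Spec}A^+/p$. The formulas $\sigma(\epsilon_1)=p\epsilon_1$ and $\sigma(\epsilon_2)=0$ define a Frobenius lift.

Let $X_0$ be an ordinary elliptic curve over $\mathbb F_p$, and put $X=\bar X=X_0\times S$. Choose $0\ne\omega\in H^1_{\rm rig}(X_0/\mathbb Q_p)$ with $F^*\omega=u\omega$ for some $u\in\mathbb Z_p^\times$. Let $E_0$ be the extension of $\mathcal O$ by $\mathcal O$ with class $\omega$. Let $E$ be the push-out of $E_0\otimes A$ along $\epsilon_1\colon\mathcal O\otimes A\to\mathcal O\otimes A$.

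Then $F^*E$ is the push-out of $E_0\otimes A$ along $pu\epsilon_1$. Since $pu$ is invertible in $A$, we have $F^*E\simeq E$.

The connecting map $A\to H^1_{\rm rig}(X_0)\otimes A$ of the extension $E$ is $a\mapsto a\epsilon_1\omega$, and its kernel is $\mathfrak m$. The extension splits over $\mathcal O\otimes\mathfrak m$ because $\epsilon_1\mathfrak m=0$. Hence
$$R^0f_{\mathcal B*}E\simeq A\oplus\mathfrak m\simeq A\oplus(A/\mathfrak m)^2,$$
which has dimension $5$ over $\mathbb Q_p$. Its pull-back by $\sigma$ is $A\oplus(A/\epsilon_1A)^2$, which has dimension $7$. The two modules are not isomorphic. ∎
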